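\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}

\title[The number of points on a space of curves]{The number of points on a space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\td}{td}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calD}{\mathscr{D}}
\newcommand{\calM}{\mathscr{M}}
\newcommand{\calP}{\mathscr{P}}
\newcommand{\calX}{\mathscr{X}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{remark}
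\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\begin{abstract}
Over a fixed finite field $\FF_q$ we show that a system of equations has at most $q^{d+o(e)}$ solutions in polynomials of degree at most $e$, where $d$ is the Krull dimension of the scheme of solutions. Nothing is assumed about the characteristic or about the singularities. We deduce Manin's rational curve conjecture over every global function field. In particular, a variety that is not uniruled has, for each $\eps>0$, a dense open subset with $O(B^\eps)$ points of height at most $B$.
\end{abstract}

\maketitle

\section*{Introduction}

The rational points of a projective variety over a global function field are the sections of a model, and those of height $q^e$ are the $\FF_q$-points of a scheme of finite type. Batyrev's heuristic for the conjectures of \cite{BM} replaces the number of these points by $q^d$, where $d$ is the dimension of the scheme; see \cite{LT} for an account in positive characteristic. Since $q$ is fixed while the scheme grows, the Lang--Weil estimates do not justify this step. B\'ezout's theorem gives the upper bound $C^eq^d$, which misses the exponent by $\log C/\log q$. Losses of this kind force $q$ to be large in results such as \cite{LG} and \cite{Sawin}, while bounds for small $q$, such as those of \cite{GH}, depend on special geometry.

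Our concern is a prediction for which no loss in the exponent can be afforded. The rational curve conjecture of Manin \cite{Manin} says that the number of points of height at most $B$ can grow like a positive power of $B$ only in the presence of rational curves. For K3 surfaces, Batyrev and Manin \cite{BM} predict $O(B^\eps)$ points outside finitely many curves. Over number fields the latter statement is open, and is known to follow from Vojta's conjecture \cite{McKinnon}.

We prove the upper bound in Batyrev's heuristic, for all varieties and all finite fields: the sections of degree at most $e$ at which the space of sections has dimension at most $d$ number at most $q^{d+o(e)}$ (Theorems (\ref{thm:main}) and (\ref{thm:sections})). Both conjectures, for global function fields of any characteristic, follow by bend and break. More precisely, a projective variety of dimension $m$ has
$$O\big(B^{2m/D+\eps}\big)$$
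points of height at most $B$ that lie on no rational curve of degree less than $D$ (Theorem (\ref{thm:curves})). Rational curves are here taken over the algebraic closure, and in the statement for K3 surfaces the uniruled ones are left out.

The proof has two parts. The first shows that many solutions produce many first order deformations. It is a determinant method in the sense of \cite{BP} and \cite{HB}, applied to the Hasse derivatives of a solution. The gain comes from the divergence of the harmonic series, as in the construction of jet differentials by Green and Griffiths \cite{GG} and by Demailly \cite{Demailly}. Jets were used to count points in characteristic $p$ by Buium and Voloch \cite{BV}.

First order deformations do not give rational curves, as the space of sections may be far from reduced. The main work of the article is the second part, which produces deformations of arbitrarily high order, and in particular of order beyond $p$. We factor the Frobenius of a field of functions into one extension with negative and one with non-negative relative tangent bundle (Proposition (\ref{prop:factor})). This factorization allows us to multiply the order of a deformation by $p$. That the non-negative part of a tangent bundle should be closed under $p$-th powers is an idea of Miyaoka \cite{Miyaoka}. A property of valuation rings in the spirit of Gabber and Ramero \cite[Ch.~6]{GR} takes the place of resolution of singularities, and we keep track of constants by means of ultraproducts with a height, as in \cite{GVF}.

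\subsection*{Structure of the article}
Section 1 contains the determinant argument, and in Section 2 we use it to count solutions with a small tangent space. Section 3 concerns valuation rings. In Section 4 we establish the factorization of Frobenius. In Section 5 we construct the deformations and prove the bound by the dimension, and in Section 6 we apply it to projective varieties.

\section{A determinant and a zero estimate}

The purpose of this section is Proposition (\ref{prop:zero}), which produces algebraic relations between polynomials that become small after a triangular change of variables.

\subsection{Notation}
Throughout, $k=\FF_q$ is a fixed finite field of characteristic $p$. On $k(t)$ and $k((1/t))$ we let $\deg$ denote the order of the pole at infinity.

Consider variables $z=z_1,\dots,z_r$ with positive integer weights $w_i$. They are divided into two groups $u$ and $y$, where $u$ consists of $N$ variables of weight one. For each variable $y_i$ we are given a polynomial $P_i\in k(t)[z]$, all of whose monomials have weight less than that of $y_i$.

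\begin{prop}\label{prop:zero}
Let $a,c>0$, and let $\Sigma\subseteq k[t]^r$ be a set on which
$$\deg u_j\le ca\qquad\text{and}\qquad \deg (y_i-P_i)\le -a$$
for all $i$ and $j$. Let $I$ be a set of $y$-variables with $\sum_{i\in I}1/w_i\ge (1+c)N+1$. Then there is a non-zero polynomial over $k(t)$ in the variables $I$ that vanishes on $\Sigma$, and whose degree is bounded in terms of $c$ and the weights.
\end{prop}

\begin{proof}
Let $\calM$ be the set of exponents of weight at most $W$, and let $\calP$ be the $k(t)$-span of the monomials $z^\mu$ with $\mu\in\calM$. Assume that no non-zero element of $\calP$ in the variables $I$ vanishes on $\Sigma$. We will bound $W$.

The polynomials $Z=(u,y-P)$ form a second coordinate system. The $Z^\mu$ with $\mu\in\calM$ form a basis of $\calP$, related to the first by a unipotent matrix. For $\sigma\in\Sigma$ let $D^\gamma_\sigma$ and $\tilde D^\gamma_\sigma$ denote the Taylor coefficients at $\sigma$ in the coordinates $z$ and $Z$. Order the exponents by increasing total degree $|\gamma|$, and those of equal degree by decreasing weight. Then $(z-z(\sigma))^\gamma$ is $(Z-Z(\sigma))^\gamma$ plus later terms. Hence $D_\sigma^\gamma$ and $\tilde D_\sigma^\gamma$ agree on
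$$\calP_\gamma=\{\Phi\in\calP \mid D^{\gamma'}_{\sigma'}\Phi=0\text{ for all }\gamma'<\gamma\text{ and all }\sigma'\in\Sigma\}.$$
Let $n_\gamma$ be the dimensions of the successive quotients of this filtration. For each $\gamma$ choose $n_\gamma$ points $\sigma$ such that the $D^\gamma_\sigma$ are independent on $\calP_\gamma$. The chosen functionals form a basis of the dual of $\calP$, so their determinant on the $z^\mu$ is a non-zero element of $k[t]$.

In a basis adapted to the filtration the matrix is block triangular. The determinant is therefore unchanged when $D$ is replaced by $\tilde D$, and we may also replace $z^\mu$ by $Z^\mu$. With $h(\mu)=ca|\mu_u|-a|\mu_y|$ we have $\deg \tilde D^\gamma_\sigma Z^\mu\le h(\mu)-h(\gamma)$. As the determinant has non-negative degree, we get
\begin{equation}\label{eq:det}
\sum_{\mu}|\mu_y|\le c\sum_\mu|\mu_u|+\sum_\gamma n_\gamma|\gamma|.
\end{equation}

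Suppose that $\Phi\in\calP$ has degree less than $o$ in the variables outside $I$, and vanishes to order $o$ at every point of $\Sigma$. It then becomes identically zero when the variables in $I$ are specialized to their values at a point of $\Sigma$. By our assumption $\Phi=0$. Consequently $\sum_{|\gamma|\ge o}n_\gamma$ is at most the number of $\mu\in\calM$ with $|\mu|-|\mu_I|\ge o$. Summing over $o\ge1$ and using \eqref{eq:det} gives
$$\sum_\mu|\mu_I|\le(1+c)\sum_\mu|\mu_u|.$$
The mean of $\mu_i$ over $\calM$ is asymptotic to $W/((r+1)w_i)$. So the last inequality fails once $W$ is large in terms of $c$ and the weights.
\end{proof}

\section{Solutions with a small tangent space}

We now apply the zero estimate to the derivatives of the solutions of a system of equations.

\subsection{The scheme of solutions}
A \emph{system of type $(m,l,D)$ and size $e$} consists of polynomials $F_1,\dots,F_l$ in $k[t][x_1,\dots,x_m]$, of degree at most $D$ in $x$ and at most $e$ in $t$, together with integers $e_1,\dots,e_m$ with $|e_i|\le e$. Here $D\geq 1$. Substitute for $x_i$ a polynomial of degree at most $e_i$ with unknown coefficients. The coefficients of the $F_j(x)$ then define an affine $k$-scheme $Y$. If $J=J(x)$ is the Jacobian matrix of $F$ at $x\in Y(k)$, then
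$$T_xY=\{v\in k[t]^m\mid \deg v_i\le e_i,\ Jv=0\}.$$
We say that $x$ has \emph{margin} $a$ if no non-zero $v\in k[t]^m$ with $\deg v_i\le e_i+a$ satisfies $Jv=0$. The estimates in this section are uniform over all systems of a given type.

\begin{lemma}\label{lem:transfer}
Let $1\le a\le e$, and put $b=(D+2)e$. If $x$ has margin $a$, then there are matrices $M\in\mathrm{GL}_m(k[t])$ and $A$ over $k[t]$, with entries of degree $O(e)$, such that
$$\deg(Mv-t^{-b}AJv)\le -a\quad\text{whenever}\quad \deg v_i\le e_i\text{ for all }i.$$
\end{lemma}

\begin{proof}
Let $\calO=k[[1/t]]$, and let $\Lambda\subseteq k((1/t))^m$ be the inverse image of $\calO^{m+l}$ under $v\mapsto((t^{-e_i-a}v_i)_i,\,tJv)$. By assumption $\Lambda\cap k[t]^m=0$. Since vector bundles on $\PP^1$ split, there is an $M\in\mathrm{GL}_m(k[t])$ with $M\Lambda\subseteq t^{-1}\calO^m$. The image of $\Lambda$ is a direct summand of $\calO^{m+l}$, so $tM$ extends to an $\calO$-linear map $\calO^{m+l}\to\calO^m$. This means that $M=M_0+A_0J$, where the entries of $A_0$ lie in $\calO$ and the $i$-th column of $M_0$ has degree less than $-e_i-a$. In particular $M$ has degree $O(e)$. We let $A$ be the polynomial part of $t^bA_0$.
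\end{proof}

\begin{lemma}\label{lem:margin}
For fixed $0<\alpha\le1$, the number of $x\in Y(k)$ with margin $a=\lceil\alpha e\rceil$ is at most $q^{o(e)}$.
\end{lemma}

\begin{proof}
Fix an integer $h\ge1$ and let $\partial^{(n)}$ be the Hasse derivatives with respect to $t$. To each $x$ with margin $a$ we attach, by Lemma (\ref{lem:transfer}), the point with coordinates
$$u=(x,A,M^{-1}),\qquad y_n=M\partial^{(n)}x\quad(1\le n<p^{2h}).$$
The number $N$ of $u$-coordinates depends only on the type, and their degrees are at most $ca$, with $c$ depending only on the type and on $\alpha$.

Applying $\partial^{(n)}$ to $F(x)=0$ gives $J\partial^{(n)}x=R_n$, where $R_n$ is a polynomial, determined by $F$, in the derivatives of order less than $n$. Substitute $\partial^{(j)}x=M^{-1}y_j$ for $j\geq 1$, and put $P_n=t^{-b}AR_n$. Then $\deg(y_n-P_n)\le-a$. A monomial of $P_n$ has degree at most $D+1$ in $u$, and its $y$-factors have indices $n_j<n$ with $\sum n_j\le n$. It follows that $\sum(2n_j-1)\le 2n-2$. So Proposition (\ref{prop:zero}) applies when the entries of $y_n$ are given the weight $(D+2)(2n-1)$.

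The relations obtained for all admissible sets $I$ cut out a variety containing our points. The number and the degrees of its geometric components are bounded independently of $e$. Fix a component, and choose a transcendence basis $I$ for the $y$-coordinates on it, going through them by increasing index. Then $\sum_{i\in I}1/w_i<(1+c)N+1$. If $r_j$ is the number of elements of $I$ of index less than $p^j$, then
$$\sum_{j=h+1}^{2h}\frac{r_j}{p^j}\le 4(D+2)\sum_{i\in I}\frac1{w_i}\le c',$$
where $c'$ does not depend on $h$. Hence $r_j\le c'Q/h$ for some $Q=p^j$ with $h<j\le 2h$. For the points on our component, the tuples $(\partial^{(n)}x)_{0\le n<Q}$ thus lie on a variety of bounded degree and of dimension at most $N+c'Q/h$.

Write $x=\sum_{i<Q}t^i\zeta_i$ with $\zeta_i\in k[t^Q]^m$. Then $\partial^{(n)}x=\sum_i\binom int^{i-n}\zeta_i$ for $n<Q$, which is an invertible linear substitution. The entries of the $\zeta_i$ lie in a set with at most $q^{e/Q+1}$ elements. A variety of dimension $\rho$ and degree $\Delta$ has at most $\Delta n^\rho$ points with coordinates in a given set of $n$ elements. So the number of $x$ is at most $q^{(N/p^h+c'/h)e+O_h(1)}$, and $h$ was arbitrary.
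\end{proof}

\begin{prop}\label{prop:tangent}
The number of $x\in Y(k)$ with $\dim T_xY\le d$ is at most $q^{d+o(e)}$, uniformly in $d$.
\end{prop}

\begin{proof}
Fix $0<\alpha\le1$ and let $a=\lceil\alpha e\rceil$. The space $V$ of polynomial solutions of $Jv=0$ with $\deg v_i\le e_i+a$ has dimension at most $d+ma$. Let $V_i$ consist of the $i$-th coordinates of those $v\in V$ with $v_1=\dots=v_{i-1}=0$, and let $d_i=\dim V_i$. Then $\sum d_i=\dim V$. At the cost of a factor $O(e^m)$ we fix the $d_i$.

The non-zero elements of $V_i$ have at most $2eq^{d_i}$ monic irreducible factors altogether. For $e$ large this is less than a fraction $1/(2m)$ of all monic irreducible polynomials of degree $d_i+a$. By averaging there are polynomials $g_i$ of degree $d_i+a$ such that, for at least half of our solutions, no $g_i$ divides a non-zero element of $V_i$. For these solutions the only $v\in V$ with $g_i\mid v_i$ for all $i$ is zero.

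Divide them into at most $q^{d+2ma}$ classes according to the residues of the $x_i$ modulo $g_i$. In the class of $x^0$ we substitute $x_i=x_i^0+g_ix_i'$ with $\deg x_i'\le e_i-\deg g_i$. This gives a system of the same type and of size $O(e)$, in which our solutions have margin $a$. By Lemma (\ref{lem:margin}) the total is at most $q^{d+2m\alpha e+o(e)}$, and $\alpha$ was arbitrary.
\end{proof}

\section{Differentials of valuation rings}

The result of this section will be used to remove local obstructions to deformation. We include a direct proof.

\begin{prop}\label{prop:torsion}
Let $L/E$ be a finite extension of fields with $L^p\subseteq E$. Let $V$ be a valuation ring of $L$, and let $W=V\cap E$. Then $\Omega_{V/W}$ is torsion free.
\end{prop}

\begin{proof}
If $V'$ is the valuation ring of an intermediate field, we have the exact sequence
$$\Omega_{V'/W}\otimes V\to\Omega_{V/W}\to\Omega_{V/V'}\to0.$$
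The first map is injective after tensoring with $L$, as a $p$-basis of the intermediate field over $E$ extends to one of $L$. By induction we may therefore assume that $L=E(x)$ has degree $p$. As $V$ is the integral closure of $W$, we may base change to the henselization and assume that $W$ is henselian.

Let finitely many non-zero elements $f(x)$ of $V$ be given, where the polynomials $f$ have degree less than $p$. All conjugates of a root $\beta$ of such an $f$ have the same distance to $x$. Their number is prime to $p$, so their mean is an element of $E$ that is at least as close to $x$. Hence there is an $a\in E$ with $|x-a|\le|x-\beta|$ for all these roots. Put $z=x-a$. Expanding the product of the factors $z+(a-\beta)$ shows that each $f(x)$ is a sum of \emph{monomials} $cz^i$, with $c\in E$, that lie in $V$.

For non-zero monomials $u,w\in V$ with exponents $i,j$ modulo $p$, we claim that
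$$\delta(u,w):=jw\,du-iu\,dw=0.$$
This is clear if $i$ or $j$ is zero. Otherwise $u^nw\in W$ for some $0<n<p$, and differentiating gives $u^{n-1}\delta(u,w)=0$. So $u^p\delta(u,w)=0$ in all cases. We also have $\delta(u,w)=-\delta(w,u)$ and $\delta(u,uw')=u\,\delta(u,w')$. Now perform $p$ steps, each time dividing one member of the pair by the member $u_n$ that divides it. We obtain
$$\delta(u,w)=\pm u_1\cdots u_p\,\delta(u_{p+1},w_{p+1}),\qquad u_{p+1}\mid w_{p+1}.$$
Since $u_n$ belongs to the next pair, $u_{n+1}$ divides $u_n$. Thus $u_{p+1}^p$ divides $u_1\cdots u_p$, and the claim follows.

Any $\omega\in\Omega_{V/W}$ is a combination of differentials of finitely many monomials in $V$, for a common $z$, with non-zero exponents. Let $w$, of exponent $j$, be one of these that divides the others. By the claim $w\,du\in V\,dw$ for every monomial $u\in V$, hence $d(uw)\in V\,dw$. So $\omega\in V\,dw$, and this module is torsion free because $dw\ne0$ in $\Omega_{L/E}$.
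\end{proof}

\section{Free and rigid extensions}

We pass to a limit in which the size of the systems tends to infinity, and study the tangent bundles of field extensions in this limit. The goal is Proposition (\ref{prop:factor}).

\subsection{Ultrapowers}\label{sub:ultra}
Fix a sequence $e=e_\nu\to\infty$ and a non-principal ultrafilter on the indices $\nu$. Limits, the symbols $O(e)$ and $o(e)$, and the words ``almost all'' refer to this ultrafilter. Let $\kappa$ be an algebraically closed field of infinite transcendence degree over $k$, and let $\KK$ be the ultrapower of $\kappa(t)$. Let $\LL\subseteq\KK$ be the subfield of sequences in $k(t)$ whose numerators and denominators have degree $O(e)$.

Each $f\in\LL$ is uniquely of the form $\sum_{i<p}t^if_i^p$ with $f_i\in\LL$. We fix a countable subfield $K_0\subseteq\LL$ that contains $k(t)$ and is stable under the maps $f\mapsto f_i$, so that $K_0=K_0^p(t)$. The fields $B,E,L$ below are countable and lie between $K_0$ and $\LL$.

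A \emph{place} $v$ is a sequence of points of $\PP^1(\kappa)$. It gives a valuation $|\cdot|_v$ on $\KK$, with ring $\calO_v$. In the same way a divisor or a vector bundle is a sequence of such objects on $\PP^1_\kappa$. A condition on the valuations of finitely many elements holds at all places if and only if, for almost all $\nu$, it holds at all points.

\subsection{Slopes}\label{sub:slopes}
The letter $S$ will denote a finite subset of $\LL^\times$, always taken to be stable under inversion. On $\KK^S$ we have the norms
$$\|\xi\|_{S,v}=\max_{f\in S}\frac{|\xi_f|_v}{\max(1,|f|_v)^2},$$
which describe the bundle $\bigoplus_{f\in S}f^*T_{\PP^1}$. When $\xi_f=\xi(f)$ for a derivation $\xi$, the norm is the maximum of $|\xi(f)|_v$ over $f\in S\cap\calO_v$.

A subspace $W\subseteq\KK^S$ defined over $\LL$ determines a subbundle $\bigoplus\calO(a_i)$ with $a_i=O(e)$. Its \emph{slopes} are the real numbers $\lim a_i/e$, and $\deg W$ is their sum. We call $W$ \emph{negative} or \emph{non-negative} if all its slopes are so. The summands of non-negative slope span a canonical subspace $W^+$, again defined over $\LL$.

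Subspaces and extensions of negative bundles are negative, and the target of a generically surjective map from a non-negative bundle is non-negative. A bundle is non-negative if and only if it is spanned by vectors whose poles have degree $o(e)$.

\subsection{Relative tangent bundles}
For fields $B\subseteq L$ and $S\subseteq L$ we let $T(L/B;S)$ be the image of $\Der_B(L,\KK)$ in $\KK^S$. It is defined over $L$. We say that $L/B$ is \emph{free} if $T(L/B;S)$ is non-negative for every $S$. We say that $L/B$ is \emph{rigid} if $T(L/B;S)$ is negative for some $S$ that generates $L$ over $B$; the same then holds for every larger $S\subseteq L$. By (\ref{sub:slopes}), a tower of two rigid extensions is rigid, and if $L/B$ is rigid then so is $LB'/B'$ for every $B'\supseteq B$.

A field $E$ is \emph{closed} if $W^+$ is defined over $E$ whenever $S\subseteq E$ and $W\subseteq\KK^S$ is defined over $E$. Every field $B$ lies in a smallest closed field $\cl(B)$, which is countable.

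\begin{lemma}\label{lem:closure}
The field $\cl(B)$ is an increasing union of rigid extensions of $B$.
\end{lemma}

\begin{proof}
It suffices to show that $B'/B$ is rigid when $S$ and $W$ are defined over $B$, and $B'$ is generated over $B$ by the ratios of the Pl\"ucker coordinates of $W^+$. Consider the coordinate systems on $\KK^S$ obtained by using, for each $f$, either $\xi_f$ or $\xi_f/f^2$. Let $S'$ consist of the ratios of non-zero Pl\"ucker coordinates of $W^+$ in each of these systems.

Applying a $B$-derivation $\xi$ of $B'$ to the coordinates of $B'$-rational vectors gives a linear map $W^+\to W/W^+$, which determines $\xi$. At any place one of the coordinate systems is orthonormal. In it, $W^+$ has an orthonormal basis whose non-zero coordinates are, up to sign, elements of $S'\cap\calO_v$. So the linear map has norm at most $\|\xi\|_{S',v}$. Thus $T(B'/B;S')$ injects into the negative bundle $\Hom(W^+,W/W^+)$.
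\end{proof}

\begin{lemma}\label{lem:foliation}
Let $E_0/B$ be finitely generated, and let $E=\cl(E_0)$. There is a field $E_1$ with $BE^p\subseteq E_1\subseteq E$ such that $E/E_1$ is free, and such that if $E_1=E$, then some field between $E_0$ and $E$ is rigid over $B$.
\end{lemma}

\begin{proof}
Write $E=\bigcup L_n$ with $L_n\supseteq E_0$ generated over $B$ by $S_n$, where the sets $S_n$ increase and exhaust $E^\times$, and where $T(L_n/E_0;S_n)$ is negative. Put $T_n=T(L_n/B;S_n)$. For $N\ge n$ restriction maps $T_N^+$ to $T_n^+$. Let $G_n\subseteq T_n^+$ be the image for $N$ large. The $G_n$ are non-negative and defined over $E$, and the maps $G_N\to G_n$ are surjective. Hence
$$\calD=\{\xi\in\Der_B(E,E)\mid \xi|_{S_n}\in G_n\text{ for all }n\}$$
maps onto the $E$-rational vectors of each $G_n$. We claim that $\calD$ is stable under brackets and $p$-th powers. For this it suffices to show that these operations give zero in $T_m/T_m^+$ for every $m$. Let the slopes of this quotient be at most $-\mu<0$.

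The kernel of $G_N\to G_n$ lies in $T(L_N/E_0;S_N)$, and is negative. So the torsion cokernel of the corresponding map of bundles has length at most $(\deg G_n-\deg G_N)e+o(e)$. In particular the numbers $\deg G_n\ge0$ decrease. Choose $n\ge m$ such that $T_m^+$ is defined over $L_n$, and such that $2^p(\deg G_n-\deg G_N)<\mu$ for all $N\ge n$.

At each place, a subspace of $T_N$ projects isometrically onto some set of coordinates in $S_N\cap\calO_v$, as one sees by choosing a largest minor. This has two consequences. First, there is a finite set $\calD_0$ of $E$-rational vectors containing an orthonormal basis of $G_n$ at each place. Secondly, an $E$-rational vector of $G_{N'}$ has finitely many $E$-rational lifts to $G_N$, among which there is at each place one of minimal norm. Indeed, we take the lifts that vanish on a set of coordinates onto which the kernel projects isomorphically.

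Starting with $n_0=n$, define $n_i$ and finite sets $\calD_i\subseteq G_{n_i}$ as follows. Choose $n_{i+1}\geq n_i$ such that $S_{n_{i+1}}$ contains the non-zero values of the elements of $\calD_i$ on $S_{n_i}$, and let $\calD_{i+1}$ consist of the lifts just described. Let $\Delta$ be the sum of the divisors of the cokernels of $G_{n_{i+1}}\to G_{n_i}$ for $0\le i<p$. Then $2^p\lim(\deg\Delta)/e<\mu$.

Fix a place $v$, and let $\rho=|\pi|_v^{-1}$ for a local equation $\pi$ of $\Delta$. Each member of an orthonormal basis in $\calD_0$ has a lift in $\calD_p$ of norm at most $\rho$, which we extend to an element $\xi$ of $\calD$. Thus
$$|\xi(g)|_v\le\rho\max(1,|g|_v)^2\quad\text{for } g\in S_{n_p}.$$
A composite of $i\le p$ of these derivations sends $S_n$ into $S_{n_i}\cup\{0\}$. By induction it sends $S_n\cap\calO_v$ to elements of absolute value at most $\rho^{2^i-1}$. So their brackets and $p$-th powers have norm at most $\rho^{2^p}$ in $T_m$.

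The bracket $\calD\times\calD\to T_m/T_m^+$ is $E$-bilinear. If $\omega=\sum_{f\in S_m}a_f\,df$ annihilates $T_m^+$, with $a_f\in L_n$, then
$$\omega([\xi,\xi'])=\sum_f\big(\xi'(a_f)\xi(f)-\xi(a_f)\xi'(f)\big).$$
So the bracket comes from a linear map $G_n\otimes G_n\to T_m/T_m^+$. By the estimate above its poles are bounded by $2^p\Delta$, and comparison of slopes shows that it is zero. As $m$ was arbitrary, $\calD$ is a Lie algebra. By the formulas of Jacobson and Hochschild, $\xi\mapsto\xi^p$ is then $p$-linear modulo $\calD$. It vanishes on $S_m$ when $\xi$ does, and so gives a linear map from the Frobenius pull-back of $G_n$ to $T_m/T_m^+$. This map is zero for the same reason, which proves the claim.

By construction $\calD$ is the dual of a quotient of $\Omega_{E/B}$. Choose elements $x_i$ whose differentials form a basis of that quotient, and let $\xi_i\in\calD$ be the dual derivations. By the claim the $\xi_i$ commute and satisfy $\xi_i^p=0$. Each element of $E$ is killed by all but finitely many of them. Taylor's formula now shows that the $x_i$ form a $p$-basis of $E$ over the field $E_1$ of constants of $\calD$. Hence $\calD=\Der_{E_1}(E,E)$ and $T(E/E_1;S_n)=G_n$, so $E/E_1$ is free.

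Finally, if $E_1=E$ then $G_0=0$. For $N$ large $T_N^+$ then lies in the negative space $T(L_N/E_0;S_N)$. Therefore $T_N^+=0$, and $L_N/B$ is rigid.
\end{proof}

\subsection{Bounded jets}
A \emph{jet of order $n$} on $L$ is a $K_0$-algebra homomorphism
$$\psi=\sum_{j<n}\psi_js^j : L\to\KK[s]/(s^n),$$
where $\psi_0$ is the inclusion. It is \emph{bounded on $S$} if there is an effective divisor $\Delta$ of degree $o(e)$ such that
$$\ord_v\psi_j(f)\ge-j\Delta(v)\quad\text{for all } v \text{ and } j, \text{ and all } f\in S\cap\calO_v.$$
In other words, $\psi(f)$ becomes integral at $v$ when $s$ is multiplied by a local equation of $\Delta$. For a unit $f$ of $\calO_v$ the conditions on $f$ and $1/f$ are equivalent. We identify derivations with jets of order two.

\begin{lemma}\label{lem:lift}
Let $L/E$ be finite and free, with $L^p\subseteq E$. For every $S\subseteq L$ there is a finite set $S'$, with $S\subseteq S'\subseteq L$, having the following property. Let $\psi$ be a jet of order $n+1\ge2$ on $L$ whose reduction modulo $s^n$ is bounded on $S'$, and whose restriction to $E$ is bounded on $S'\cap E$. Then $\psi-s^n\xi$ is bounded on $S$ for some $\xi\in\Der_E(L,\KK)$.
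\end{lemma}

\begin{proof}
Let $V$ be a valuation ring of $L$. By Proposition (\ref{prop:torsion}) the differentials of the elements of $S\cap V$ generate a free submodule of $\Omega_{V/V\cap E}$. It has a basis $df_1,\dots,df_r$ with $f_i\in S\cap V$, and these remain independent in $\Omega_{L/E}$. The relations $df=\sum a_{f,i}\,df_i$, for $f\in S\cap V$, hold already in $\Omega_{R/R_0}$ for some finitely generated rings $R_0\subseteq V\cap E$ and $R_0\subseteq R\subseteq V$. The Riemann--Zariski space of $L$ is quasi-compact. We can therefore choose finitely many such data so that every valuation ring of $L$ contains one of the rings $R$. Let $S'$ contain $S$ and generators of all these $R$ and $R_0$.

Let $\Delta$ be a divisor for both boundedness assumptions. Let $v$ be a place, let $\pi$ be a local equation of $\Delta$, and take one of the data with $R\subseteq\calO_v$. Choose $\xi_v\in\Der_E(L,\KK)$ with $\xi_v(f_i)=\psi_n(f_i)$. By the assumptions,
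$$\pi^n(\psi_n-\xi_v) : R\to\KK/\calO_v$$
is a derivation that vanishes on $R_0$. It kills the $f_i$, hence all of $S\cap V$. That set contains $f$ or $1/f$ for each $f\in S$. So $\psi-s^n\xi_v$ satisfies at $v$ the inequalities required on $S$.

Thus, for almost all $\nu$, the inequalities can be met at each point of $\PP^1$. The local solutions form a torsor under the bundle $T(L/E;S)(n\Delta)$. As $L/E$ is free, the $H^1$ of this bundle vanishes after $\Delta$ is increased by a divisor of degree $o(e)$. The torsor then has a global section.
\end{proof}

\begin{prop}\label{prop:factor}
Let $L$ be finitely generated over $K_0$, and let $B=K_0L^p$. There is a rigid extension $E/B$ such that $EL/E$ is free.
\end{prop}

\begin{proof}
Consider the closed fields $E\supseteq B$ for which $EL/E$ is free; one of them is $\cl(L)$. The degree $[EL:E]$ is at most $[L:B]$, and we choose $E$ so that it is maximal. Fix generators of $L$ over $K_0$, and let $E_0$ be obtained by adjoining to $B$ the field of definition of their ideal of relations over $E$. For $B\subseteq E'\subseteq E$ we have $[E'L:E']\ge[EL:E]$, with equality if and only if $E_0\subseteq E'$. In that case every $E'$-derivation of $E'L$ extends to an $E$-derivation of $EL$, so $E'L/E'$ is free. In particular we may assume that $E=\cl(E_0)$. Let $E_1$ be given by Lemma (\ref{lem:foliation}). It suffices to show that $E_1=E$.

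The field $E_1$ is closed. Indeed, let $E'\subseteq E$ be rigid over $E_1$. As $E/E_1$ is free, comparison of slopes shows that every $E_1$-derivation of $E$ vanishes on $E'$. Since $E^p\subseteq E_1$ this gives $E'=E_1$, and we apply Lemma (\ref{lem:closure}).

The extension $EL/E_1$ is free. To see this let $S\subseteq EL$, and take $S'$ from Lemma (\ref{lem:lift}) for $EL/E$. Enlarge $S'$ by the non-zero coefficients of the elements of $S$ with respect to a $p$-basis of $EL/E$. Then an $E_1$-derivation of $EL$ that kills $S'\cap E$ agrees on $S$ with an $E$-derivation. The space $T(E/E_1;S'\cap E)$ is spanned by bounded derivations. These extend to $EL$ because $(EL)^p\subseteq E_1$, and by the lemma the extensions can be chosen bounded on $S$. Together with the non-negative space $T(EL/E;S)$ they span $T(EL/E_1;S)$, which is therefore non-negative.

Every $E_1$-derivation of $E_1L$ extends to $EL$, so $E_1L/E_1$ is free too. By maximality $[E_1L:E_1]=[EL:E]$. Hence $E_0\subseteq E_1$, and $E=\cl(E_0)\subseteq E_1$.
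\end{proof}

\section{The dimension of the scheme of solutions}

In this section we show that a typical member of a large set of solutions has many jets of every order, and we derive the bound by the dimension.

\subsection{A typical solution}\label{sub:typical}
Let a sequence of systems of a fixed type be given, with sizes $e=e_\nu\to\infty$ and schemes $Y_\nu$. Let $\Sigma_\nu\subseteq Y_\nu(k)$ be non-empty, and put
$$\delta=\lim\,(\log_q\#\Sigma_\nu)/e.$$
We choose the field $K_0$ of (\ref{sub:ultra}) so that it contains the coefficients of the $F_j$ and the elements $t^{e_i}$.

Consider data consisting of a finite list $G$ of polynomials in $K_0[y_1,\dots,y_r]$, an $m$-tuple $R$ of rational functions in $K_0(y_1,\dots,y_r)$, an integer $c$, and a rational number $\delta'<\delta$. For each of these countably many data we choose representing sequences, and clear the denominators of $G$. Call $x\in\Sigma_\nu$ \emph{bad} for the datum if $x=R(y)$ for a solution $y\in k[t]^r$ of $G(y)=0$, with $0\le\deg y_i\le ce$, at which the tangent space for the degree bounds $\deg y_i$ has dimension at most $\delta'e$.

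By Proposition (\ref{prop:tangent}) there are at most $q^{\delta'e+o(e)}$ bad points, so their proportion in $\Sigma_\nu$ tends to zero. By a diagonal choice there are $\sigma_\nu\in\Sigma_\nu$ such that, for each datum, $\sigma_\nu$ is not bad for almost all $\nu$. They define a point $\sigma\in\LL^m$.

Let $L$ be finitely generated over $K_0$, and let $\xi\in\Der_{K_0}(L,\KK)$. The values of $\xi$ on a set of generators are sequences in $\kappa(t)$. If $\tau_\nu$ is the transcendence degree over $k$ of the field of definition of their $\nu$-th terms, we put $\td(\xi)=\lim\tau_\nu/e$. This does not depend on the generators.

\begin{prop}\label{prop:jets}
Let $L\supseteq K_0(\sigma)$ be finitely generated over $K_0$, let $S\subseteq L$, and let $M=2p^j$ with $j\ge0$. There is a jet $\psi$ of order $M$ on $L$ that is bounded on $S$ and has $\td(\psi_1)\ge\delta$.
\end{prop}

\begin{proof}
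Let first $M=2$. We may assume that $S$ generates $L$. Write each $f\in S$ as a quotient $a/b$ of coprime polynomials, and let $y$ be the tuple of all these. Let $G$ generate the ideal of $y$ over $K_0$, and write $\sigma=R(y)$. Since $\sigma$ is not bad, the tangent space at $y$ has dimension at least $\delta e-o(e)$. A generic $\kappa$-point of it defines a derivation of $K_0(y)$, which is bounded on $S$ with $\Delta=0$. Its value on $f$ determines its values on $(a,b)$ up to a constant multiple of $(a,b)$. So its restriction to $L$ has $\td\ge\delta$.

Assume now that the statement holds for $M$ and all $L$. We prove it for $pM$. Let $B=K_0L^p$ and $E$ be as in Proposition (\ref{prop:factor}). Put $S_{pM}=S$, and for $n=pM-1,\dots,M$ let $S_n$ be the set that Lemma (\ref{lem:lift}) attaches to $S_{n+1}$ and $EL/E$. Choose $S'\subseteq E$ containing $S_M\cap E$ and generators over $K_0$ of both $B$ and $E$, and such that $T(E/B;S')$ is negative. For $f=a/b$ in $S'$, with $a$ and $b$ coprime, write
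$$a=\sum_{i<p}t^ia_i^p,\qquad b=\sum_{i<p}t^ib_i^p,\qquad c_f=(a_0,\dots,a_{p-1},b_0,\dots,b_{p-1}).$$
Let $S''$ consist of the ratios of the non-zero entries of $c_f$, for each $f\in S'$, and let $L'=K_0(S'')$. As $K_0=K_0^p(t)$ we have $E\subseteq L'^p(t)$. For $g\in EL$ the element $g^p$ lies in $E$, and uniqueness of the expansion in (\ref{sub:ultra}) gives $g\in L'$. Thus $EL\subseteq L'$.

By induction there is a jet $\chi$ of order $M$ on $L'$ with $\td(\chi_1)\ge\delta$, which is bounded on $S_M\cup S''$ by a divisor $\Delta$. The $p$-th power of an element of $\KK[s]/(s^M)$ is well defined modulo $s^{pM}$. So
$$\varphi\Big(\sum_{i<p}t^ig_i^p\Big)=\sum_{i<p}t^i\chi(g_i)^p$$
defines a jet of order $pM$ on $L'^p(t)$. It involves only powers of $s^p$, and it agrees with $\chi$ modulo $s^M$.

The jet $\varphi$ is bounded on $S'$ by the divisor $\Delta+\infty$. Indeed, let $f=a/b$ be in $S'\cap\calO_v$, and let $c$ be an entry of $c_f$ with $|c|_v$ maximal. Then $|b|_v=\max(|a|_v,|b|_v)\ge|c|_v^p$. At a finite place this holds as $a$ and $b$ are coprime, and at infinity because the terms of each sum have distinct degrees modulo $p$. After $s$ is multiplied by a local equation of $\Delta+\infty$, the coefficients of the positive powers of $s$ in $\varphi(a/c^p)$ and $\varphi(b/c^p)$ are integral. Hence so is their quotient $\varphi(f)$.

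We now construct jets $\psi^{(n)}$ of order $n$ on $EL$, for $M\le n\le pM$, that are bounded on $S_n$, agree with $\varphi$ on $E$, and agree with $\chi$ modulo $s^M$. We start with the restriction of $\chi$. Let $\psi^{(n)}$ be given, and let $x_1,\dots,x_r$ be a $p$-basis of $EL/E$. Any lift of $\psi^{(n)}(x_i)$ has $p$-th power $\chi(x_i)^p=\varphi(x_i^p)$. So $\psi^{(n)}$ lifts to a jet of order $n+1$ that agrees with $\varphi$ on $E$, and Lemma (\ref{lem:lift}) corrects this lift to $\psi^{(n+1)}$. The restriction $\psi$ of $\psi^{(pM)}$ to $L$ is bounded on $S$, and $\psi_1=\chi_1|_L$.

It remains to see that $\td(\psi_1)\ge\td(\chi_1)$. Let $\kappa'\subseteq\kappa$ be, for each $\nu$, the algebraic closure of the field of definition of $\Delta$ and of the values of $\psi_1$ on generators of $L$. Its transcendence degree is $\td(\psi_1)e+o(e)$. The coefficient $\varphi_p$ is a $K_0$-derivation with $\varphi_p(g^p)=\chi_1(g)^p$, so its values on $B$ are defined over $\kappa'$. It gives a section of $T(E/K_0;S')(p\Delta+p\infty)$. Since $T(E/B;S')$ is negative, it is the only section with these values on $S'\cap B$. Hence $\varphi_p(f)$ is defined over $\kappa'$ for all $f\in S'$.

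The tuple $c_f$ has no common zero, and defines a map $\PP^1\to\PP^{2p-1}$ of some degree $h$. The derivation $\chi_1$ gives a vector field along this map, with poles bounded by $\Delta$. By the Euler sequence it is represented by a tuple $(\dot a_i,\dot b_i)$ of sections of $\calO(h)(\Delta)$. For $\dot a=\sum t^i\dot a_i^p$ and $\dot b=\sum t^i\dot b_i^p$ we have
$$b\dot a-a\dot b=b^2\varphi_p(f).$$
This equation determines $(\dot a,\dot b)$ up to adding $\lambda(a,b)$, where the poles of $\lambda$ are bounded by $p\Delta+p\infty$. So $(\dot a,\dot b)$ lies in an affine space of dimension $o(e)$ defined over $\kappa'$. Consequently the $\dot a_i$ and $\dot b_i$, and with them the values of $\chi_1$ on $S''$, are defined over an extension of $\kappa'$ of transcendence degree $o(e)$.
\end{proof}

The next lemma converts jets into dimension. It is a crude relative of the multiplicity inequality in \cite{dFEM}.

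\begin{lemma}\label{lem:bezout}
Let $I\subseteq\bar k[z_1,\dots,z_n]$ be generated by polynomials of degree at most $D$ vanishing at the origin, and let $d$ be the dimension of its zero set there. Let $\gamma\in(s\kappa[s])^n$ be a zero of $I$ modulo $s^M$. If the coefficients of $s$ in $\gamma$ generate a field of transcendence degree $\tau$, then $M^{\tau-d}\le(4D)^n$.
\end{lemma}

\begin{proof}
Let $\calO$ be the local ring of affine space at the origin. Let $\mathfrak a\subseteq\calO$ be generated by $n-d$ general linear combinations of the given polynomials and by the $M$-th powers of $d$ general linear forms. By B\'ezout's theorem $\dim\calO/\mathfrak a\le D^nM^d$. As $\mathfrak a$ has $n$ generators,
$$\dim\calO/\mathfrak a^n\le\binom{2n-1}{n}D^nM^d\le(4D)^nM^d.$$
The elements of $\mathfrak a^n$ vanish on $\gamma$ modulo $s^{nM}$. Choose $\tau$ coordinates whose linear terms in $\gamma$ are algebraically independent. No non-zero polynomial of degree less than $nM$ in these coordinates vanishes on $\gamma$ modulo $s^{nM}$. Hence $\dim\calO/\mathfrak a^n\ge\binom{nM-1+\tau}{\tau}\ge M^\tau$.
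\end{proof}

\begin{thm}\label{thm:main}
Fix $q$, a type $(m,l,D)$ and $\eps>0$. For every system of this type and of sufficiently large size $e$, and for every $d\ge0$, we have
$$\#\{x\in Y(\FF_q)\mid\dim_xY\le d\}\le q^{d+\eps e}.$$
\end{thm}

\begin{proof}
Suppose there are counterexamples $(Y_\nu,d_\nu)$ with $e_\nu\to\infty$. Apply (\ref{sub:typical}) to the sets $\Sigma_\nu$ being counted. Then $\delta\ge\lim d_\nu/e+\eps$. Let $L=K_0(\sigma)$, and let $S$ contain $\sigma_i$ and $t^{-e_i}\sigma_i$ for each non-zero coordinate $\sigma_i$. For a fixed $M=2p^j$ let $\psi$ be the jet of Proposition (\ref{prop:jets}), with divisor $\Delta$. As $F$ has coefficients in $K_0$ we have $F(\psi(\sigma))=0$.

Let $g$ be the monic polynomial defining the finite part of $\Delta$. By boundedness, $g^n\psi_n(\sigma_i)$ is a polynomial of degree at most $e_i+n\deg\Delta$. Let $Y'$ be the scheme of solutions with the degree bounds $e_i+M\deg\Delta$. Replacing $s$ by $gs$ in $\psi(\sigma)$ gives, for almost all $\nu$, a point of $Y'$ over $\kappa[s]/(s^M)$ that lifts $\sigma_\nu$. Its linear term has transcendence degree at least $\delta e-o(e)$.

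The scheme $Y'$ is defined by equations of degree at most $D$ in at most $me+o(e)$ variables. As $Y$ is cut out in $Y'$ by $o(e)$ equations, $Y'$ has dimension at most $d_\nu+o(e)$ at $\sigma_\nu$. Lemma (\ref{lem:bezout}) now gives $\eps\log M\le m\log(4D)$. This is false for $M$ large.
\end{proof}

\begin{rem}
The theorem also applies to congruences. Let $f\in k[x_1,\dots,x_m]$ be non-constant. The system $f(x)=t^nz$ shows that the scheme $J_n$ of solutions modulo $t^n$ has at most $q^{\dim J_n+o(n)}$ rational points. Hence $|f|^{-\lambda}$ is integrable on $k[[t]]^m$ whenever $\lambda<\inf_n(m-\dim J_n/n)$. The infimum is the log canonical threshold of $f$, by Musta\c t\u a's formula in the form proved by Zhu \cite{Zhu}. In characteristic zero the corresponding statement is obtained by resolution of singularities.
\end{rem}

\section{Rational points and rational curves}

We now let $C$ be a smooth, projective and geometrically connected curve over $k$, with function field $K$.

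\subsection{The space of sections}
Let $X\subseteq\PP^n_K$ be a closed subscheme, and let $\calX\subseteq\PP^n\times C$ be its schematic closure. The points of $X(K)$ are the $k$-points of the scheme $\Sec$ of sections of $\calX\to C$. The \emph{degree} of a section $\sigma$ is the degree of $\sigma^*\calO(1)$, and the height of the corresponding point is $q^{\deg\sigma}$.

\begin{thm}\label{thm:sections}
Let $\eps>0$. For $e$ sufficiently large and all $d\geq 0$, the number of $\sigma\in\Sec(k)$ with $\deg\sigma\le e$ and $\dim_\sigma\Sec\le d$ is at most $q^{d+\eps e}$.
\end{thm}

\begin{proof}
The ideal of $\calX$ is generated by finitely many sections of $\calO(D)\boxtimes\mathscr N$, for some $D$ and some line bundle $\mathscr N$ on $C$. For a line bundle $\mathscr L$ on $C$ these equations define a closed subscheme $Y_{\mathscr L}$ of the affine space $H^0(C,\mathscr L)^{n+1}$. The open subscheme of tuples without a common zero maps to $\Sec$, and the non-empty fibres have dimension one. So each $\sigma$ to be counted comes from a $k$-point of some $Y_{\mathscr L}$, with $0\le \deg\mathscr L\le e$, at which the dimension is at most $d+1$.

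Fix a finite map $\pi : C\to\PP^1$. The $O(e)$ line bundles in question have the form $\mathscr L_0\otimes\pi^*\calO(j)$, with $0\le j\le e$ and $\mathscr L_0$ in a finite set. Write $\pi_*\mathscr L_0=\bigoplus\calO(c_i)$. Sections of $\mathscr L$ are then tuples of polynomials of degrees at most $c_i+j$, and the equations become polynomial equations over $k[t]$ that do not depend on $j$. We conclude by Theorem (\ref{thm:main}).
\end{proof}

\subsection{Bend and break}\label{sub:bend}
We use the following result of Miyaoka and Mori (\cite{MM}, see \cite[Prop.~3.5]{Debarre}), valid over any algebraically closed field. Let $H$ be an ample divisor on a projective variety, let $f$ be a non-constant map to it from a smooth projective curve, and let $b\ge1$ distinct points be given on the curve. If the space of maps that agree with $f$ at these points has positive dimension at $f$, then a rational curve $\Gamma$ with $H\cdot\Gamma\le2(\deg f^*H)/b$ passes through the image of one of the points.

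\begin{thm}\label{thm:curves}
Let $K$ be any global function field, let $X\subseteq\PP^n_K$ be closed of dimension $m$, and let $D\ge1$ be an integer. For every $\eps>0$, the number of points of $X(K)$ of height at most $B$ that lie on no rational curve of degree less than $D$ in $X_{\bar K}$ is $O(B^{2m/D+\eps})$.
\end{thm}

\begin{proof}
Let $P$ be such a point, and let its section $\sigma$ have degree at most $e$. Put $b=\lfloor 2e/D\rfloor+3$. By Theorem (\ref{thm:sections}) it suffices to show that $\dim_\sigma\Sec\le mb$.

Suppose not, and choose distinct points $c_1,\dots,c_b$ of $C(\kappa)$ lying over the generic point of $C$. Each gives an embedding $K\to\kappa$, under which the fibre of $\calX$ over $c_i$ is $X_\kappa$ and $\sigma(c_i)=P$. As these fibres have dimension $m$, there is an irreducible curve in $\Sec_\kappa$ through $\sigma$ along which the values at the $c_i$ are constant. It sweeps out a surface in $\calX_\kappa$.

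Apply (\ref{sub:bend}) to this surface, with $H$ the sum of the hyperplane class and $D$ times a fibre over $C(\kappa)$. We get a rational curve $\Gamma$ through some $\sigma(c_i)$ with
$$H\cdot\Gamma\le 2(e+D)/b<D.$$
Hence $\Gamma$ lies in the fibre over $c_i$ and has degree less than $D$. The maps $\PP^1\to X$ of a given degree that send $0$ to $P$ form a $K$-scheme of finite type. So such a curve exists also over $\bar K$, contrary to the choice of $P$.
\end{proof}

\begin{cor}
Let $X\subseteq \PP^n_K$ be a geometrically integral projective variety over a global function field. For an open subset $U$, let $N_U(B)$ be the number of points of $U(K)$ of height at most $B$.
\begin{enumerate}
\item[\upshape{(i)}] If no rational curve in $X_{\bar K}$ meets $U_{\bar K}$, then $N_U(B)=O(B^\eps)$ for every $\eps>0$.
\item[\upshape{(ii)}] If $X_{\bar K}$ is not uniruled, then for every $\eps>0$ there is a dense open subset $U$ with $N_U(B)=O(B^\eps)$.
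\end{enumerate}
\end{cor}

\begin{proof}
Take $D>2m/\eps$ in the theorem; this gives (i). The union of the rational curves of degree less than $D$ is constructible and invariant under the automorphisms of $\bar K/K$. If it is dense, then one of finitely many families of such curves dominates $X_{\bar K}$, which is then uniruled. In (ii) we can therefore let $U$ be the complement of its closure.
\end{proof}

\begin{rem}
Inseparable unirulings are included in (ii). On a smooth uniruled surface the second $\ell$-adic cohomology is spanned by algebraic classes. So the corollary proves the prediction of Batyrev and Manin for every K3 surface over $K$ of geometric Picard number less than $22$.
\end{rem}

\begin{rem}
The argument gives no explicit rate for the term $o(e)$ in Theorem (\ref{thm:main}), and it gives no lower bounds. It relies on derivatives with respect to $t$ and on Frobenius, and says nothing about number fields.
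\end{rem}

\end{document}
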